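\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathscr X}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}
\title{Variations of Ricci-flat metrics on hybrid spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of Ricci-flat K\"ahler metrics near a large complex structure limit with any number of parameters, simultaneously at all length scales.

For every polarized semistable maximal degeneration of Calabi--Yau manifolds, the normalized metric tensors converge in measure as the parameter tends to a non-resonant point of the hybrid space of Amini and Nicolussi. These points have full measure in each stratum over the origin and include all points of maximal rank. The limit is a tower of Hessian metrics, one for each layer, and is given by the expected leading exponent of a determinant at random points of the skeleton. Along an arbitrary sequence of parameters, the same description holds on a subsequence. For intersections of quadrics we obtain the limit in closed form in every dimension.
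\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the \emph{hybrid limit} of \emph{Ricci-flat metrics} on degenerating Calabi--Yau manifolds.

Let $X$ be a projective manifold of dimension $n$ with a nowhere vanishing holomorphic $n$-form $\Omega$ and an ample line bundle $L$. By Yau's theorem \cite{Yau}, $c_1(L)$ contains a unique K\"ahler form $\omega$ such that $\omega^n$ is proportional to $|\Omega|^2$. Kontsevich--Soibelman \cite{KS} and Gross--Wilson \cite{GW} predicted that, near a large complex structure limit, $\omega$ is governed by a real Monge--Amp\`ere equation. For one-parameter families, this is now known on most of the volume, by work of Li \cite{Li23,Li26} and Blum--Liu \cite{BL}. A moduli space usually has many parameters, and this leads to the following question.

\begin{question}\label{q}
Let $X_t$ approach a large complex structure limit in a family with several parameters. What is the limit of the Ricci-flat metrics $\omega_t$, and how does it depend on the way $t$ approaches the boundary?
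\end{question}

When the parameters vanish at incomparable speeds, the metric has several length scales. Rescaling to diameter one, or passing to a valuation of rank one, retains only the largest. For canonical measures on Riemann surfaces, Amini and Nicolussi \cite{AN25} showed that the right way to record all scales is a hybrid space of higher rank. They later treated the Poisson equation \cite{AN22}, which they view as the one-dimensional case of the Monge--Amp\`ere problem. We show that their hybrid space also governs the nonlinear problem in every dimension.

\subsection{Maximal degenerations and hybrid points}
Let $B$ be a smooth affine variety and let $t=(t_e)_{e\in E}$ be local parameters at a point $0\in B$. We work near $0$ and write $B^*=\{\prod t_e\ne0\}$. Let $f\colon\X\to B$ be a projective morphism with connected fibers of dimension $n\geq1$, and let $L$ be a line bundle on $\X$. We assume that:
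\begin{itemize}
\item $f$ is \emph{semistable}: $\X$ is smooth, and the divisor $\sum_{i\in I}D_i$ of $\prod t_e$ on $\X$ is reduced with simple normal crossings;
\item for $t\in B^*$, the fiber $X_t$ has trivial canonical bundle and $L|_{X_t}$ is ample.
\end{itemize}
Semistable models exist after an alteration of the base \cite{ALT}. Let $\Omega$ be a generator of $f_*K_{\X/B}$ near $0$. A \emph{corner} is a point of $f^{-1}(0)$ which lies on $n+|E|$ of the divisors $D_i$ and at which $\Omega$ does not vanish. We assume that the degeneration is \emph{maximal}, that is, that there is a corner.

Put $\ell_e=-\log|t_e|$. Following \cite{AN25}, a \emph{hybrid point} $x$ over $0$ consists of an ordered partition $(\pi_1,\dots,\pi_r)$ of $E$ into \emph{layers}, and of numbers $x_e>0$ with sum one on each layer. With $\Lambda_j=\sum_{e\in\pi_j}\ell_e$, convergence $t\to x$ means that
\[
\Lambda_r\to\infty,\qquad \Lambda_{j+1}/\Lambda_j\to0,\qquad \ell_e/\Lambda_j\to x_e\quad(e\in\pi_j).
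\]
Every sequence in $B^*$ tending to $0$ has a subsequence converging to a hybrid point.

We call $x$ \emph{non-resonant} if in each layer the numbers $x_e$ are linearly independent over $\mathbb Q$. This holds for almost every point with a given partition. It also holds for every point of maximal rank $r=|E|$.

\subsection{The layered skeleton}
Each $D_i$ lies over one divisor $\{t_{e(i)}=0\}$. We write $\ell_i=\ell_{e(i)}$ and $x_i=x_{e(i)}$, and place $i$ in the layer of $e(i)$.

At a corner $q$, choose algebraic local equations $z_i$ of the divisors through $q$ such that $t_e=\prod_{e(i)=e}z_i$. Fix an order on $I$ and omit the first coordinate over each $e$. The remaining $n$ functions are coordinates on $X_t$ near $q$. Set
\[
\xi_i=\log|z_i|,\qquad y_i=\xi_i/\ell_i .
\]
In the limit, $y$ ranges over the open product of simplices
\[
\sigma_q=\Bigl\{y\in\R^n\ \Big|\ y_i<0,\ \textstyle\sum_{e(i)=e}y_i>-1\text{ for all }e\Bigr\},
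\]
and the arguments of the $z_i$ range over a torus $\T$.

Given $x$, group the coordinates by layers and write $y=(\mathbf y_1,\dots,\mathbf y_r)$. Keep the corners for which $(\dim\mathbf y_1,\dots,\dim\mathbf y_r)$ is lexicographically largest, and call this vector $(d_1,\dots,d_r)$. The \emph{layered skeleton} $\Sigma_x$ is the disjoint union of their faces $\sigma_q$. As $t\to x$, the regions over $\Sigma_x$ carry asymptotically all the volume of $X_t$. The normalized volume converges to a probability measure $\mu=\rho\,dy$ on $\Sigma_x$, with $\rho$ constant on each face (Lemma~\ref{lem:volume}).

Over $\Sigma_x$ we define the \emph{normalized metric} $G_t$, a positive Hermitian matrix, by
\begin{equation}\label{eq:G}
\omega_t=\frac{\mathrm i}{4\pi}\sum_{i,i'}G_t(i,i')\,\frac{d\log z_i}{\sqrt{\ell_i}}\wedge\frac{d\log\bar z_{i'}}{\sqrt{\ell_{i'}}}.
\end{equation}
It is defined on any given compact subset of $\Sigma_x\times\T$ once $t$ is close to $0$. Put $V=(L|_{X_t})^n/n!$.

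\subsection{Continuity of Ricci-flat metrics on the hybrid space}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $x$ be a non-resonant hybrid point. As $t\to x$ in $B^*$, the matrices $G_t$ converge in measure on $\Sigma_x\times\T$ to a field $H^x$ of real positive definite matrices, which depends only on $x$. It is invariant under $\T$ and block diagonal,
\[
H^x=\operatorname{diag}\bigl(H_1(\mathbf y_1),\,H_2(\mathbf y_1,\mathbf y_2),\,\dots,\,H_r(\mathbf y_1,\dots,\mathbf y_r)\bigr).
\]
On each face there are functions $U_j(\mathbf y_1,\dots,\mathbf y_j)$, convex in $\mathbf y_j$, such that almost everywhere
\begin{equation}\label{eq:structure}
H_j(i,i')=\frac1{\sqrt{x_ix_{i'}}}\,\frac{\partial^2U_j}{\partial y_i\,\partial y_{i'}},\qquad \prod_{j=1}^r\det H_j=V\rho .
\end{equation}
\end{thm}

Thus, off a set of arbitrarily small relative volume, $\omega_t$ is $(1+o(1))$-bi-Lipschitz to an orthogonal sum of $r$ semi-flat blocks. The $j$-th block has $d_j$ directions of length about $\Lambda_j^{1/2}$ and $d_j$ circles of length about $\Lambda_j^{-1/2}$. No condition is imposed on the arguments of the $t_e$, or on how fast the ratios $\Lambda_j/\Lambda_{j+1}$ grow.

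\subsection{A formula for the limit}
In \cite{AN25}, the limit of the canonical measures is an expectation over layered spanning trees, which are the dominant monomials of a determinant. The limit of the Ricci-flat metrics has a description of the same kind.

Let $s_1,\dots,s_N$ be sections of $L^k$ that form a basis on the general fiber, and put
\[
S_k(z^1,\dots,z^N)=\det\bigl(s_\alpha(z^\beta)\bigr)_{\alpha,\beta=1}^N .
\]
Draw $y^1,\dots,y^N\in\Sigma_x$ independently with law $\mu$, and let $z^\beta\in X_t$ lie over $y^\beta$. Almost surely, a single Laurent monomial $\prod_\beta(z^\beta)^{m^\beta}$ dominates $S_k$ as $t\to x$ (Lemma~\ref{lem:dominant}). Define
\begin{equation}\label{eq:Pk}
P^k(y)=\frac1k\,\EE\bigl[m^1\,\big|\,y^1=y\bigr]\in\R^n .
\end{equation}
For non-resonant $x$, this map is determined by $x$ and by finitely many Taylor exponents of $S_k$.

\begin{thm}\label{thm:formula}
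The maps $P^k$ are uniformly bounded. If $P$ is any weak limit point of $(P^k)$ as $k\to\infty$, then $x_iP_i=\partial U_j/\partial y_i$ for $i$ in layer $j$, with functions $U_j$ as in Theorem~\ref{thm:main}.
\end{thm}

The description extends to all approaches to the origin.

\begin{thm}\label{thm:all}
Every sequence in $B^*$ tending to $0$ has a subsequence, converging to a hybrid point, along which the conclusions of Theorems~\ref{thm:main} and~\ref{thm:formula} hold, except that the limit may depend on the subsequence. Along a holomorphic arc no extraction is needed.
\end{thm}

\subsection{Applications and outlook}
At points of maximal rank the limit can be completely explicit. Let $a_1,b_1,\dots,a_n,b_n$ be independent linear forms on $\mathbb P^{2n+1}$, let $Q_0,\dots,Q_n$ be general quadrics, and consider the Calabi--Yau $n$-folds
\begin{equation}\label{eq:quadrics}
X_t=\{Q_0=0,\quad a_jb_j=t_jQ_j\ \ (1\le j\le n)\},\qquad L=\mathcal O(1).
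\end{equation}
There are two corners, given by $a=b=Q_0=0$. We take $z_j=a_j/c$, where $c$ is a general linear form, so that both faces are the cube $(-1,0)^n$.

\begin{thm}\label{thm:quadrics}
Put $\tau_j=1-|2y_j+1|$. If $\ell_n\to\infty$ and $\ell_{j+1}/\ell_j\to0$ for all $j<n$, then $G_t$ converges in measure to the diagonal matrix with entries
\[
H_j=\frac{2}{(n-j+1)\,\tau_j}\ \prod_{i\le j}\tau_i^{1/(n-i+1)} .
\]
\end{thm}

Three questions are left open. We do not know whether the limit at a resonant point is independent of the sequence. We treat only hybrid points lying over a maximal degeneration. Finally, our convergence is in measure, and we prove nothing about smooth convergence or Gromov--Hausdorff limits at the intermediate scales.

\subsection{Notes and references to related work}
In one parameter, the limit of the volume forms was found by Boucksom and Jonsson \cite{BJ}, and that of the potentials by Li \cite{Li25}. Metric convergence on the generic region follows from \cite{Li23,Li26,BL}, and holds there in a stronger topology than ours. Those proofs use the non-Archimedean Monge--Amp\`ere equation and valuatively independent bases, neither of which is used here. One cannot simply iterate them: they control potentials up to $o(\Lambda_1)$, and this error can be much larger than the whole second layer.

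Multiscale limits of flat tori are studied in \cite{AN23}. The fractional powers in Theorem~\ref{thm:quadrics} are those of the Calabi ansatz, which occurs in the one-parameter degenerations of \cite{SZ,LiInt,LT25}.

Formula \eqref{eq:Pk} is a higher rank tropical form of Berman's conjectural determinantal formula for Calabi--Yau potentials on a fixed manifold \cite{Ber}; see \cite{Hul} for a related construction on real tori. The use of a model metric to bound traces, as in Lemma~\ref{lem:trace}, follows Li and Tosatti \cite{LT24}. Peak sections built after correcting a holonomy appear in the work of Donaldson and Sun \cite{DS}. Theorem~\ref{thm:quadrics} uses the theorem of Carlier, Galichon and Santambrogio \cite{CGS} that optimal transport for hierarchical costs converges to the Knothe map.

\subsection{Organization of the paper}
The proof compares two bounds for an entropy. Section~\ref{sec:prel} defines this entropy for limits of slopes of plurisubharmonic metrics. In Section~\ref{sec:det} we show that the determinant yields a limit of nonnegative entropy, because the exponents $m^\beta$ on one face are distinct. Section~\ref{sec:vol} proves an inequality in the opposite direction, valid for all metrics, by counting holomorphic sections. In Section~\ref{sec:proof} we apply it to the average of the Ricci-flat and the determinantal metric, and conclude by strict concavity of $\log\det$. Section~\ref{sec:ex} treats the quadrics.

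\subsection{Basic notation}
We write $dd^c=\frac{\mathrm i}\pi\partial\bar\partial$ and use additive notation for line bundles and metrics. A metric $w$ has norm $|s|e^{-w}$, and is \emph{psh} if $dd^cw\ge0$. Psh metrics may be singular.

From now on, $t$ runs through a sequence converging to a hybrid point $x$, and $\Sigma=\Sigma_x$. A bold letter with index $j$ denotes the components in layer $j$. The symbols $\mathbf y_{<j}$ and $\mathbf y_{\geq j}$ have the obvious meaning, and $\partial_j$ is the derivative in $\mathbf y_j$. We put $\ell y=(\ell_iy_i)_i$ and $\langle\mathbf m_j,\mathbf y_j\rangle=\sum x_im_iy_i$, summed over layer $j$. The gradient for this pairing is $\nabla^x$. The torus $\T$ carries its Haar probability measure. Constants $c,C>0$ do not depend on $t$ or $k$.

\section{Preliminaries}\label{sec:prel}

\subsection{The volume form}

\begin{lem}\label{lem:volume}
There is a positive function $\rho$ on $\Sigma$, constant on faces and depending only on $x$, such that $\int_\Sigma\rho\,dy=1$ and $\det G_t\to V\rho$ locally uniformly on $\Sigma\times\T$.
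\end{lem}

\begin{proof}
Let $Z_t=\int_{X_t}|\Omega|^2$, and consider the sector where $\Lambda_1\ge\dots\ge\Lambda_r\ge C$ and $\ell_e\ge x_e\Lambda_j/2$ for $e\in\pi_j$. The monodromy is unipotent, and $\Omega$ generates the canonical extension of the Hodge line bundle. The Hodge norm estimates say that the norm of such a generator is comparable to a monomial on each sector (\cite[Theorem 5.21]{CKS}, \cite{Kas}; see also \cite[\S4]{BKT}). Thus $Z_t\asymp\prod_j\Lambda_j^{d'_j}$ for some integers $d'_j$.

Write $\operatorname{div}\Omega=\sum\alpha_iD_i$ with $\alpha_i\ge0$. Given a point of $f^{-1}(0)$, let $\alpha_e$ be the least $\alpha_i$ among the components over $e$ through this point, and let $b_e+1$ be the number of components attaining it. In polar coordinates one sees that a small neighborhood of the point contributes to $Z_t$ an amount comparable to $\prod_e\ell_e^{b_e}\exp(-2\alpha_e\ell_e)$. We have $\sum b_e\le n$, and the point is a corner exactly when $\sum b_e=n$ and all $\alpha_e$ vanish. Taking all $\Lambda_j$ equal gives $\sum d'_j=n$.

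Let $b_{\le j}$ and $d'_{\le j}$ be the sums over the first $j$ layers, and put $\Lambda_{r+1}=1$. The ratio of the local contribution to $Z_t$ is comparable to
\[
\prod_{j}(\Lambda_j/\Lambda_{j+1})^{b_{\le j}-d'_{\le j}}\ \exp\Bigl(-2\sum_e\alpha_e\ell_e\Bigr),
\]
and it is bounded on the sector. Let $s$ be the first layer containing some $\alpha_e>0$, with $s=r+1$ if there is none. Letting $\Lambda_1=\dots=\Lambda_j\to\infty$ with the other scales fixed gives $b_{\le j}\le d'_{\le j}$ for $j<s$. Hence the ratio is $O(\Lambda_s^Ce^{-c\Lambda_s})$ if $s\le r$. It is $O(1/\Lambda_r)$ if $s=r+1$ and the point is not a corner.

So only corners contribute in the limit. Near a corner $q$ we have $\Omega=g_q\bigwedge dz_i/z_i$ with $g_q(q)\neq0$. Up to a universal constant, the contribution of $q$ is $(|g_q(q)|^2|\sigma_q|+o(1))\prod_i\ell_i$. The dominant corners are therefore those of $\Sigma$. Finally, $V^{-1}\det G_t$ is the density of $|\Omega|^2/Z_t$ on $\Sigma\times\T$. The lemma follows, with $\rho$ proportional to $|g_q(q)|^2\prod_ix_i$ on $\sigma_q$.
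\end{proof}

\subsection{A model metric}
Fix a relatively ample line bundle $A$ on $\X$, with a smooth metric $\psi_A$ whose curvature $\omega_0$ is K\"ahler near $f^{-1}(0)$. Let $u_i\le0$ be the logarithm of the norm of the canonical section of $\mathcal O(D_i)$ for some smooth metric. On $X_t$ we have $|u_i|\le\ell_i+C$ and $-C\omega_0\le dd^cu_i\le C\omega_0$. So for a small constant $c_0>0$, the metric $a_t=\psi_A+c_0\sum_{i\in I}u_i^2/\ell_i$ has curvature
\begin{equation}\label{eq:model}
\varpi_t=dd^ca_t\ \ge\ c\Bigl(\omega_0+\sum_{i\in I}\frac{du_i\wedge d^cu_i}{\ell_i}\Bigr).
\end{equation}

\subsection{Slopes and entropy}
Fix algebraic frames of $L$ and $A$ at each corner. Let $w$ be a psh metric on $(L+\varepsilon A)|_{X_t}$, with $\varepsilon\in[0,1]$ rational. The average $\bar w(\xi)$ of its local weight over $\T$ is convex. Its \emph{slope map} and its \emph{normalized Hessian} are
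\[
p(y)=\nabla\bar w(\ell y),\qquad \mathcal H(w)(i,i')=\sqrt{\ell_i\ell_{i'}}\,\frac{\partial^2\bar w}{\partial\xi_i\partial\xi_{i'}}=\sqrt{\ell_i/\ell_{i'}}\ \frac{\partial p_i}{\partial y_{i'}} .
\]
We regard $\mathcal H(w)$ as a positive semidefinite matrix of measures on $\Sigma$. If $dd^cw=\omega_t$, then $\mathcal H(w)$ is the average of $G_t$ over $\T$.

\begin{lem}\label{lem:trace}
The mass of $\mathcal H(w)$ on a compact subset of $\Sigma$ is bounded independently of $w$ and $t$.
\end{lem}

\begin{proof}
Near a corner, $u_i-\xi_i$ is smooth on $\X$. So \eqref{eq:model} gives $\varpi_t\ge c\sum d\xi_i\wedge d^c\xi_i/\ell_i$ there. The mass of the trace of $\mathcal H(w)$ is therefore at most $C\int_{X_t}dd^cw\wedge\varpi_t^{n-1}=C(L+\varepsilon A)\cdot A^{n-1}$.
\end{proof}

\begin{defi}
A bounded map $P\colon\Sigma\to\R^n$ is \emph{attainable} if it is the limit in $L^1_{\rm loc}$, along our sequence, of the slope maps of psh metrics on $L|_{X_t}$.
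\end{defi}

Attainable maps form a convex set. A bounded $L^1$-limit of attainable maps is attainable, by a diagonal argument. By Mazur's lemma, so is a weak limit of uniformly bounded attainable maps.

Let $P$ be attainable. By Lemma~\ref{lem:trace}, $\mathbf P_j$ does not depend on $\mathbf y_{>j}$, and within layer $j$ the matrix $(x_i\,\partial P_i/\partial y_{i'})$ is symmetric and positive semidefinite. Hence $\mathbf P_j=\nabla^xU_j$, where $U_j(\mathbf y_{\le j})$ is convex in $\mathbf y_j$. Define $H_j$ by the first formula in \eqref{eq:structure}, using the absolutely continuous part of the Hessian. Put $H(P)=\operatorname{diag}(H_1,\dots,H_r)$. The \emph{entropy} of $P$ is
\[
\mathscr E(P)=\int_\Sigma\log\frac{\det H(P)}{V\rho}\,d\mu\ \in[-\infty,\infty).
\]
This is well defined: $\int\det H_j\,d\mathbf y_j$ is at most the volume of a cube containing the image of $\mathbf P_j$, so $\log^+\det H_j$ is integrable.

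\section{Tropical determinants}\label{sec:det}

In this section we prove that the weak limits of the maps $P^k$ are attainable and have nonnegative entropy.

\subsection{The dominant monomial}

\begin{lem}\label{lem:bounded}
For every nonzero $s\in H^0(X_t,kL)$, the slope map of $\frac1k\log|s|$ is bounded by a constant independent of $s$, $k$ and $t$.
\end{lem}

\begin{proof}
Let $g$ be the expression of $s$ in the frame at a corner. By Jensen's formula, it suffices to bound by $Ck$ the winding number of $g$ on any circle $|z_i|=R$, with the other coordinates fixed, on which $g$ has no zero.

This circle lies on an algebraic curve of bounded degree. On that curve $z=z_i$ has degree at most $C$ and $g$ has degree at most $Ck$. So $F(z,g)=0$ for an irreducible polynomial $F$ of bidegree at most $(Ck,C)$. A point of the circle where $g\in e^{\mathrm i\alpha}\R$ also satisfies $\bar F(R^2/z,e^{-2\mathrm i\alpha}g)=0$. For general $\alpha$ these two curves in $\mathbb P^1\times\mathbb P^1$ are distinct, because $\{F=0\}$ is not invariant under infinitely many rotations of $g$. By B\'ezout's theorem there are at most $Ck$ such points, and this bounds the winding number.
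\end{proof}

Fix $k$ and corners $q^1,\dots,q^N$. In the corresponding charts, expand
\[
S_k=\sum_{m\in\Z^{nN}}S_{k,m},\qquad S_{k,m}=c_m(t)\prod_\beta(z^\beta)^{m^\beta},
\]
with $c_m$ holomorphic at $0$. We call the sequence $t\to x$ \emph{regular} if, for every $k$ and every choice of corners, the following hold:
\begin{itemize}
\item the sections $s_\alpha$ can be chosen to form a basis on $X_t$ for all but finitely many $t$;
\item each $c_m(t)$ is eventually zero or eventually nonzero;
\item for the nonzero ones, each $\Lambda_j^{-1}\log|c_m/c_{m'}|$ has a limit in $[-\infty,\infty]$.
\end{itemize}
By Kodaira vanishing and base change, finitely many global sections of $kL$ span $H^0(X_t,kL)$ for all $t\in B^*$. So every sequence has a regular subsequence, by a diagonal argument. Along a holomorphic arc, all sequences are regular and give the same limits.

\begin{lem}\label{lem:nonres}
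If $x$ is non-resonant, every sequence $t\to x$ is regular, and the above limits depend only on $x$.
\end{lem}

\begin{proof}
Let $\nu\ne\nu'$ in $\Z^E$ differ first in layer $j$. Then $(\nu-\nu')\cdot\ell/\Lambda_j$ tends to $\sum_{e\in\pi_j}(\nu_e-\nu'_e)x_e\neq0$. A nonzero holomorphic germ is a finite sum of distinct monomials times units. It is therefore asymptotic to a nonzero multiple of a single monomial $t^\nu$, and $\nu$ depends only on $x$. All assertions follow.
\end{proof}

For the rest of this section the sequence is regular.

\begin{lem}\label{lem:dominant}
For almost every $(y^1,\dots,y^N)\in\Sigma^N$, with $y^\beta\in\sigma_{q^\beta}$, there is an exponent $m$ such that $S_k=(1+o(1))S_{k,m}$ uniformly on the tori over the $y^\beta$. It depends only on these points, on $x$, and on the limits in the definition of regularity. Moreover:
\begin{enumerate}
\item the pairs $(q^\beta,m^\beta)$ are distinct, and $|m^\beta|\le Ck$;
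\item among the indices $\beta$ with a given value of $(q^\beta,\mathbf m^\beta_{<j})$, there is a function $c$ on the set of occurring values of $\mathbf m_j$ such that $\mathbf m_j^\beta$ is the unique maximizer of $\langle\mathbf m_j,\mathbf y_j^\beta\rangle-c(\mathbf m_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
The fiber product over $B$ of the $N$ charts is the germ of a toric variety at its fixed point. Let $\mathfrak m$ be the maximal ideal of its local ring. The $S_{k,m}$ are the Fourier components of $S_k$ under $\T^N$. They generate an ideal $\mathfrak a$, which is already generated by those with $m$ in some finite set $F$.

Write $S_{k,m}$, for $m\notin F$, in terms of these generators and take Fourier components. The coefficients then have nonzero weight, so they vanish at the fixed point. Thus $S_{k,m}\in\mathfrak{ma}$. Since ideals are $\mathfrak m$-adically closed, $S_k-\sum_{m\in F}S_{k,m}\in\mathfrak{ma}$ as well. All these functions are $o(\max_{m\in F}|S_{k,m}|)$ on our tori.

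Let $m,m'\in F$ have nonzero coefficients and differ first in layer $j$. Then
\[
\Lambda_j^{-1}\log|S_{k,m}/S_{k,m'}|\ \longrightarrow\ \lim\Lambda_j^{-1}\log|c_m/c_{m'}|+\sum_\beta\langle\mathbf m_j^\beta-\mathbf m_j'^\beta,\mathbf y_j^\beta\rangle ,
\]
which is nonzero almost everywhere. So one term dominates all the others.

Permuting the exponents of points on the same face changes $c_m$ by the sign of the permutation. Hence these exponents are distinct. The bound in (1) follows from Lemma~\ref{lem:bounded}.

By dominance, a permutation among indices with the same $(q^\beta,\mathbf m_{<j}^\beta)$ cannot increase $\sum_\beta\langle\mathbf m_j^\beta,\mathbf y_j^\beta\rangle$. For almost every configuration, it strictly decreases this sum whenever it changes some $\mathbf m_j^\beta$. Consider the complete directed graph on the occurring values, and give the edge from $\mathbf m$ to $\mathbf m'$ the weight $\max\{\langle\mathbf m'-\mathbf m,\mathbf y_j^\beta\rangle\mid\mathbf m_j^\beta=\mathbf m\}$. Every cycle has negative weight. So there is a function $c$ such that each weight is less than $c(\mathbf m')-c(\mathbf m)$. This is (2).
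\end{proof}

For almost every $(y^2,\dots,y^N)$, fix points $z^2,\dots,z^N\in X_t$ over them. The slope map of $\frac1k\log|S_k(\cdot,z^2,\dots,z^N)|$ converges boundedly and almost everywhere to $y^1\mapsto m^1/k$. This map is therefore attainable. So are its average $P^k$ and every weak limit point of $(P^k)$.

\subsection{The entropy of the limit}

\begin{prop}\label{prop:entropy}
Every weak limit point $P$ of $(P^k)$ satisfies $\mathscr E(P)\ge0$.
\end{prop}

\begin{proof}
Let $Y=(y^1,\dots,y^N)$ be the random configuration. Choose $\beta$ uniformly and independently, and write $(q,y,m)=(q^\beta,y^\beta,m^\beta)$. Denote Shannon entropy by $\Ent$. By Lemma~\ref{lem:dominant}(1) and the chain rule,
\[
\log N=\Ent(q\mid Y)+\sum_j\Ent(\mathbf m_j\mid q,\mathbf m_{<j},Y).
\]
We have $N\sim Vk^n$ and $\Ent(q\mid Y)\to-\int\log(\rho|\sigma_q|)\,d\mu$. Write $\sigma_q=\prod_j\sigma_{q,j}$ according to layers. It suffices to prove, for each $j$ with $d_j\ge1$, that along the subsequence defining $P$,
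\begin{equation}\label{eq:layer}
\limsup_k\bigl[\Ent(\mathbf m_j\mid q,\mathbf m_{<j},Y)-d_j\log k\bigr]\le\int\log\bigl(|\sigma_{q,j}|\det H_j\bigr)\,d\mu .
\end{equation}

Call $(q^\beta,\mathbf m^\beta_{<j})$ the \emph{class} of $\beta$. Let $\Gamma$ be the empirical distribution of $(\mathbf y_j,\mathbf m_j/k)$ over the indices in the class of $\beta$. Pass to a subsequence which realizes the limsup and along which $(q,y,\mathbf m_j/k,\Gamma)$ converges in law. Denote the limit by $(q,y,\mathbf p,\Gamma)$. Given $(q,\Gamma)$, the law of $(\mathbf y_j,\mathbf p)$ is $\Gamma$. Also $\EE[\mathbf p\mid q,y]=\mathbf P_j(y)$.

\smallskip\noindent
\emph{Claim. In the limit, given $(q,\mathbf y_{<j},\Gamma)$, the variable $\mathbf y_{\ge j}$ is uniformly distributed.}

\smallskip
Condition on all $(q^\beta,\mathbf y^\beta_{<j})$. By Lemma~\ref{lem:dominant}(2), the classes of the $N$ points are determined by the sets of occurring values and by the functions $c$, in the layers before $j$. These functions involve $W=O(k^{n-1})$ real parameters, and enter only through the signs of at most $NW^2$ affine functions of the parameters. Hence at most $\exp(O(k^{n-1}\log k))=e^{o(N)}$ assignments of classes are possible.

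Let $b$ be a continuous function on the closed faces with $\int b\,d\mathbf y_{\ge j}=0$. Apply Hoeffding's inequality, with a union bound over these assignments and over the at most $2^W$ choices of a sign for each class. We obtain
\[
\sup_{|a|\le1}\Bigl|\frac1N\sum_\beta a(\text{class of }\beta)\,b(y^\beta)\Bigr|\to0
\]
in probability. So in the limit $\EE[a(q,\Gamma)\,b(y)]=0$ for every continuous $a$, which proves the claim.

\smallskip
In particular, the first marginal of $\Gamma$ is uniform. Its support is cyclically monotone, by Lemma~\ref{lem:dominant}(2) and passage to the limit. By Rockafellar's theorem, $\mathbf p=\nabla^xU_\Gamma(\mathbf y_j)$ for a convex function $U_\Gamma$. Let $H_\Gamma$ be its almost everywhere Hessian, normalized as in \eqref{eq:structure}.

Within each class, spread each atom $\mathbf m_j/k$ uniformly over its cube of side $1/k$. The bracket in \eqref{eq:layer} is the expected differential entropy of the resulting measure. On probability measures on a fixed cube, differential entropy is upper semicontinuous and bounded above. So the limsup is at most the expected differential entropy of the second marginal of $\Gamma$.

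This entropy is $-\infty$ unless the marginal is absolutely continuous. In that case it equals the mean of $\log(|\sigma_{q,j}|\det H_\Gamma)$ over $\sigma_{q,j}$, by McCann's change of variables formula \cite[Theorem 4.4]{McC}. Hence the left side of \eqref{eq:layer} is at most $\EE\log(|\sigma_{q,j}|\det H_\Gamma(\mathbf y_j))$.

Finally, the claim shows that $\mathbf P_j(\mathbf y_{<j},\cdot)=\EE[\nabla^xU_\Gamma\mid q,\mathbf y_{<j}]$. Singular parts of Hessians of convex functions are nonnegative, so $H_j\ge\EE[H_\Gamma\mid q,\mathbf y_{<j}]$. Concavity of $\log\det$ gives \eqref{eq:layer}.
\end{proof}

\section{The layered volume inequality}\label{sec:vol}

A \emph{box} is a compact set $K\subset\Sigma$ obtained by contracting every closed face towards its barycenter by one common ratio. It is a product over the layers on each face.

Fix even smooth mollifiers supported in the unit ball. For a quantity attached to layer $j$, a superscript $\delta$ denotes mollification at scale $\delta$ \emph{in the variable $\mathbf y_j$ only}. For a psh metric $w$ with slope map $p$, put
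\[
\Jac^\delta(w)=\prod_{j=1}^r\det\partial_j\mathbf p_j^\delta\ \ge0 .
\]
Throughout, $\delta=1/k$ and $k$ runs through the factorials.

\begin{prop}\label{prop:volume}
Let $w_t$ be psh metrics on $L|_{X_t}$ and let $K$ be a box. After passing to a subsequence in $t$, we have for every $M_0>0$
\[
\limsup_{\delta\to0}\ \limsup_{t\to x}\ \int_K\min\bigl(M_0,\Jac^\delta(w_t)\bigr)\,dy\ \le\ V .
\]
\end{prop}

We will select about $k^n\int\Jac^\delta$ points at which the slope is close to $\frac1k\Z^n$. A small perturbation of the metric then produces one holomorphic section for each point. The slopes in a later layer may oscillate rapidly in the earlier variables, and for this reason the points are selected at random.

\subsection{A local lemma}

\begin{lem}\label{lem:local}
Let $\varphi_\nu$ be psh functions on the domain $\{|\xi|<R\}\subset(\C^*)^n$, and suppose that the mass of $dd^c\varphi_\nu$ tends to zero. Let $p_\nu$ be a subgradient at $0$ of the torus average $\bar\varphi_\nu$. Then there are holomorphic functions $F_\nu$ such that $\varphi'_\nu=\varphi_\nu-\operatorname{Re}F_\nu-p_\nu\cdot\xi$ satisfies $e^{-2k\varphi'_\nu}\to1$ in $L^1_{\rm loc}$ for every $k$.
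\end{lem}

\begin{proof}
The domain is Stein. So $dd^c$ maps the Fr\'echet space of real $L^1_{\rm loc}$ functions whose $dd^c$ has order zero onto the Fr\'echet space of exact real $(1,1)$-currents of order zero. By the open mapping theorem, there are pluriharmonic $h_\nu$ with $\varphi_\nu-h_\nu\to0$ in $L^1_{\rm loc}$.

Write $h_\nu=\operatorname{Re}F_\nu+b_\nu\cdot\xi$. Averaging over $\T$ and using convexity gives $p_\nu-b_\nu\to0$. Thus the psh functions $\varphi'_\nu$ tend to zero in $L^1_{\rm loc}$. Convergence of the exponentials follows from the Demailly--Koll\'ar theorem \cite[Theorem 0.2]{DK}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:volume}}
We choose parameters in the following order: a rational $\varepsilon\in(0,1)$, a large $M$, a large $\kappa$ depending on $\varepsilon$ and $M$, a large integer $a_0$, a large $k$, and finally $t$. Put $\eta=2^{-2a_0}$. Constants $C$ may depend on $K$ but not on these parameters, and constants $C_M$ may also depend on $M$.

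Let $p$ be the slope map of $w'=w_t+\varepsilon a_t$. Then $\Jac^\delta(w_t)\le\Jac^\delta(w')$.

\subsubsection{Good points}
Take a slightly larger box $K'$, and let $\bar{\mathbf p}_j(\mathbf y_{\le j})$ be the mean of $\mathbf p_j$ over the variables $\mathbf y_{>j}$ in $K'$. By Lemma~\ref{lem:trace}, the derivatives of $\mathbf p_j$ in these variables have mass $O(\sqrt{\Lambda_{j+1}/\Lambda_j})$. The Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\|\mathbf p_j-\bar{\mathbf p}_j\|_{L^1(K')}\to0 .
\end{equation}
Because of the term $\varepsilon a_t$, the map $\bar{\mathbf p}_j^\delta(\mathbf y_{<j},\cdot)$ is strictly monotone in the coordinates $\xi$, hence injective.

After passing to a subsequence, we have for every $\eta>0$
\begin{equation}\label{eq:regular}
\lim_{\delta\to0}\limsup_{t\to x}\bigl|\{y\in K\mid|\bar{\mathbf p}_j-\bar{\mathbf p}_j^\delta|>\eta\delta/2\}\bigr|=0 .
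\end{equation}
Indeed, for uniformly random $\mathbf y_{<j}$, the map $\bar{\mathbf p}_j(\mathbf y_{<j},\cdot)$ minus its mean is a random element of $L^1$ with bounded expected total variation. These laws are tight, and a subsequential limit is carried by $BV$ maps. A $BV$ map $g$ is differentiable in the $L^1$ sense almost everywhere \cite[Theorem 3.83]{AFP}. Since the mollifier is even, $(g-g^\delta)/\delta\to0$ almost everywhere. For fixed $\delta$, the functional $\int\min(1,|g-g^\delta|/\delta)$ is bounded and continuous on $L^1$. This proves \eqref{eq:regular}. By a diagonal argument, one subsequence serves for all $\varepsilon$.

Say that $\mathbf y_{\le j}$ is \emph{good in layer $j$} if the total variation of $\bar{\mathbf p}_j(\mathbf y_{<j},\cdot)$ on the ball of radius $3\delta$ about $\mathbf y_j$ is at most $M\delta^{d_j}$. In that case, on the ball of radius $2\delta$,
\begin{equation}\label{eq:lip}
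|\partial_j\bar{\mathbf p}_j^\delta|\le CM,\qquad|\partial_j^2\bar{\mathbf p}_j^\delta|\le CM/\delta .
\end{equation}
Put $R_t=\Lambda_r^{1/(n+2)}$. Let $\mathscr G\subset K$ be the set of $y$ such that:
\begin{itemize}
\item[(a)] $y$ is good in every layer;
\item[(b)] $|\mathbf p_j(y)-\bar{\mathbf p}_j^\delta(y)|\le\eta\delta$ for all $j$;
\item[(c)] the mass of $dd^cw'$ on $\{|\xi-\ell y|<R_t\}$, for the flat metric of $(\C^*)^n$, is at most $1/R_t$.
\end{itemize}
By Lemma~\ref{lem:trace}, the mass in (c) has mean $O(R_t^n/\Lambda_r)$. Markov's inequality, \eqref{eq:poincare} and \eqref{eq:regular} give
\begin{equation}\label{eq:bad}
\limsup_{\delta\to0}\limsup_{t\to x}|K\setminus\mathscr G|\le C/M .
\end{equation}

\subsubsection{Random selection}
We view $\sigma_q$ inside $\R^I$. Set $y_i=0$ if $q\notin D_i$, and recover the omitted coordinates from $\sum_{e(i)=e}y_i=-1$. For fixed $j$, any two of the factors $\sigma_{q,j}$ are then equal or disjoint.

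Let $h=2^{-a}\delta$ with $a_0<a\le2a_0$. On each of the distinct factors $\sigma_{q,j}$, place a uniformly random translate of the grid $h\Z^{d_j}$. Choose numbers $\theta_i$, $i\in I$, uniformly in $[0,\delta]$. All these choices are independent. Near $q$, the function $\sum\theta_iu_i$ has slope $\theta^q$ in $\xi$, where $\theta^q_i$ is $\theta_i$ minus the number attached to the omitted coordinate over $e(i)$. The translated lattice $\delta\Z^n-\theta^q$ is uniformly random, and its layers are independent.

\emph{Select} a point $y\in\mathscr G\cap\sigma_q$ if, for every $j$, the following holds: $\mathbf y_j$ is a grid point, and the image under $\bar{\mathbf p}_j^\delta(\mathbf y_{<j},\cdot)$ of the cube of side $h$ centered at $\mathbf y_j$ meets layer $j$ of $\delta\Z^n-\theta^q$.

By \eqref{eq:lip}, this image has diameter at most $CMh<\delta$. So it meets the lattice with probability $k^{d_j}$ times its volume, which is $(kh)^{d_j}(\det\partial_j\bar{\mathbf p}_j^\delta+O(C_Mh/\delta))$. The expected number of selected points is therefore
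\begin{equation}\label{eq:count}
k^n\Bigl(\int_{\mathscr G}\prod_j\det\partial_j\bar{\mathbf p}_j^\delta\,dy+O(C_M2^{-a_0})\Bigr).
\end{equation}

\subsubsection{Separation}
Call a selected point $y$ \emph{crowded in layer $j$} if some selected point $y'$, on any face, satisfies $\mathbf y'_{<j}=\mathbf y_{<j}$ and $0<|\mathbf y'_j-\mathbf y_j|\le\kappa h$ in $\R^I$. For large $k$, the points $\mathbf y_j$ and $\mathbf y'_j$ then lie in the same factor. We show that few points are crowded if $a$ is well chosen.

Fix $j$, $\mathbf y_{<j}$ and $\theta$. On each face over $\mathbf y_{<j}$, consider the preimages of the lattice under $\bar{\mathbf p}^\delta_j(\mathbf y_{<j},\cdot)$ that lie within $\delta$ of a point good in layer $j$. On one face these preimages are $\delta/(CM)$-separated, by \eqref{eq:lip} and injectivity. Over all faces, they therefore form at most $C_Mk^{d_j}$ pairs at distance at most $\delta$. These pairs depend neither on $h$ nor on the grid.

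A crowded point gives such a pair, at a distance $s\le2\kappa h\le\delta$, whose members lie in different cubes of the grid. For a given pair, this has probability at most $\min(1,Cs/h)$. The sum of this bound over all dyadic $h\geq s/(2\kappa)$ is at most $C\log\kappa$.

The points $\mathbf y_{<j}$ that pass the selection in the earlier layers have intensity at most $C_Mk^{d_1+\dots+d_{j-1}}$. Each $\mathbf y_{\le j}$ has on average at most $C_Mk^{d_{j+1}+\dots+d_r}$ selected completions. The layers are independent. Hence the expected number of crowded points, averaged over $a$, is at most $C_Mk^n(\log\kappa)/a_0$.

Delete all crowded points. By \eqref{eq:count}, for some choice of $a$, $\theta$ and the grids, the remaining set $\mathscr S$ satisfies
\begin{equation}\label{eq:lower}
k^{-n}\#\mathscr S\ \ge\ \int_{\mathscr G}\prod_j\det\partial_j\bar{\mathbf p}_j^\delta\,dy-C_M\frac{\log\kappa}{a_0}.
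\end{equation}
If two points of $\mathscr S$ first differ in layer $j$, then they differ there by more than $\kappa h$.

\subsubsection{The perturbation}
For $y\in\mathscr S\cap\sigma_q$, the selection rule and (b) give $m\in\Z^n$ with
\begin{equation}\label{eq:BS}
|p(y)+\theta^q-m/k|\le\gamma/2,\qquad\text{where }\gamma=CMh .
\end{equation}
We now add to the metric a smoothed cone of slope $\gamma$ at each of these points, one layer at a time.

Let $\mathbf Y_j=(u_i/\ell_i)$, with $i$ running over all elements of $I$ in layer $j$. This map is defined on all of $X_t$. Let $0\le\chi\le1$ be a cutoff function supported in the ball of radius $1/2$ and equal to one near $0$. For each of the distinct initial segments $\nu=(\mathbf y_1,\dots,\mathbf y_j)$ of points of $\mathscr S$, put
\[
g_\nu=\gamma\,\chi_\nu\,\phi_\nu,\qquad\chi_\nu=\prod_{j'\le j}\chi\Bigl(\frac{\mathbf Y_{j'}-\mathbf y_{j'}}{\kappa h}\Bigr),\qquad\phi_\nu=\Bigl(1+\sum_{i\text{ in layer }j}(u_i-\ell_iy_i)^2\Bigr)^{1/2}.
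\]
By the separation, the $g_\nu$ with a given $j$ have disjoint supports.

View $g_\nu$ as a function of the $u_i$. It involves only indices with $\ell_i\ge c\Lambda_j$. On its support $\phi_\nu\le C\kappa h\Lambda_j$, and each derivative of $\chi_\nu$ in $u_i$ costs a factor $C/(\kappa h\ell_i)$. So the gradient of $g_\nu$ is $O(\gamma)$, and its Hessian is $\gamma\chi_\nu\operatorname{Hess}\phi_\nu$ plus a matrix with entries
\[
O\Bigl(\frac{\gamma\Lambda_j}{\kappa h\,\ell_i\ell_{i'}}\Bigr)=O\Bigl(\frac{M}{\kappa\sqrt{\ell_i\ell_{i'}}}\Bigr).
\]
Also $\operatorname{Hess}\phi_\nu\ge\phi_\nu^{-3}$ on layer $j$. Take $\kappa$ large compared with $M/\varepsilon$, and then $k$ large. By \eqref{eq:model}, the smooth metric
\[
\Phi=\varepsilon a_t+\sum_i\theta_iu_i+\sum_\nu g_\nu
\]
on $\varepsilon A|_{X_t}$ satisfies
\begin{equation}\label{eq:curv}
dd^c\Phi\ \ge\ \frac\varepsilon2\varpi_t+\gamma\sum_\nu\chi_\nu\phi_\nu^{-3}\sum_{i\text{ in the last layer of }\nu}du_i\wedge d^cu_i .
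\end{equation}

\subsubsection{Counting sections}
We claim that, for $t$ close to $x$,
\begin{equation}\label{eq:upper}
\#\mathscr S\le h^0(X_t,K_{X_t}+kL+k\varepsilon A)=k^n\Bigl(\frac{(L+\varepsilon A)^n}{n!}+O(1/k)\Bigr).
\end{equation}
The equality follows from Kodaira vanishing, and its error term does not depend on $t$. For the inequality, fix all parameters except $t$. Arguing by contradiction along a subsequence, we may assume that $h$ and $\#\mathscr S$ are constant, and that $\theta$ and the vectors $p(y)+\theta^q-m/k$ converge.

Near a point $y\in\mathscr S$, put $\zeta=\xi-\ell y$. On bounded sets in $\zeta$, each $u_i-\ell_iy_i$ converges smoothly to an affine function of $\zeta$. For the $n$ coordinates of the chart this function is $\zeta_i$ plus a constant. On such sets, eventually $\chi_\nu=1$ for the initial segments of $y$, and $\chi_\nu=0$ for all other $\nu$. Thus $\sum_\nu g_\nu\to\gamma\phi(\zeta)$, where $|\zeta|-C\le\phi\le C(1+|\zeta|)$. By \eqref{eq:curv}, $dd^c\Phi$ is eventually at least $c\gamma(1+|\zeta|)^{-3}$ times the flat metric.

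Fix $R$. By (c), Lemma~\ref{lem:local} applies to $w'$ on $\{|\zeta|<R+2\}$. Together with \eqref{eq:BS}, it gives a local holomorphic section
\[
s_y=\mathrm{const}\cdot e^{kF}z^m\bigwedge_i dz_i/z_i
\]
of $K_{X_t}+kL+k\varepsilon A$ for which
\[
|s_y|^2e^{-2k(w_t+\Phi)}\longrightarrow e^{-2k(b\cdot\zeta+\gamma\phi(\zeta))}\quad\text{in }L^1_{\rm loc},\qquad|b|\le\gamma/2,
\]
as densities for the flat measure. The limit is $O(e^{-k\gamma|\zeta|})$.

Cut $s_y$ off between $|\zeta|=R$ and $|\zeta|=R+1$. In the limit, its $L^2$ norm is bounded below independently of $R$. The squared $L^2$ norm of its $\bar\partial$, measured with the K\"ahler form $k\,dd^c\Phi$, is $O(R^{n+3}e^{-k\gamma R})$. Here the constants may depend on the fixed parameters, but not on $R$. The cut-off sections have disjoint supports, since $\ell_ih\to\infty$.

So for large $R$, and then $t$ close to $x$, the ratio $\|\bar\partial s\|/\|s\|$ is as small as we wish on their span. The curvature of $k(w_t+\Phi)$ is at least $k\,dd^c\Phi$. By the H\"ormander estimate for singular metrics \cite{Dem}, the distance from $s$ to the holomorphic sections is at most $C\|\bar\partial s\|$. Orthogonal projection to holomorphic sections is therefore injective on the span. This proves \eqref{eq:upper}.

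\subsubsection{Conclusion}
By \eqref{eq:poincare}, the integrand in \eqref{eq:lower} differs from $\Jac^\delta(w')$ by a quantity that tends to zero in measure as $t\to x$. Combining \eqref{eq:bad}, \eqref{eq:lower} and \eqref{eq:upper}, we find that the left side in Proposition~\ref{prop:volume} is at most
\[
\frac{(L+\varepsilon A)^n}{n!}+C_M\frac{\log\kappa}{a_0}+\frac{CM_0}M .
\]
Let $a_0\to\infty$, then $M\to\infty$, and then $\varepsilon\to0$. \qed

\section{Proof of the main theorems}\label{sec:proof}

The following result characterizes the limit as the maximizer of the entropy.

\begin{thm}\label{thm:compare}
Every attainable map $P$ satisfies $\mathscr E(P)\le0$. If $\mathscr E(P)=0$, then $G_t\to H(P)$ in measure and $\det H(P)=V\rho$ almost everywhere.
\end{thm}

\begin{proof}
Assume $\mathscr E(P)\ge0$ and write $H=H(P)$. Then each $\log\det H_j$ is integrable. It suffices to prove that $G_t\to H$ in measure, since Lemma~\ref{lem:volume} then gives $\det H=V\rho$ and $\mathscr E(P)=0$.

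Let $\varphi_t$ be a metric on $L|_{X_t}$ with curvature $\omega_t$. Let $\psi_t$ be psh metrics whose slope maps converge to $P$. Denote by $G_{t,j}$ the diagonal blocks of $G_t$, and by $\bar G_{t,j}$ their torus averages. Fix a box $K$.

For fixed $\delta$, the mollified $j$-th diagonal block of $\mathcal H(\psi_t)$ converges in $L^1(K)$ to a matrix which is at least $H_j^\delta$. Apply Proposition~\ref{prop:volume} to $\frac12(\varphi_t+\psi_t)$. Along a subsequence, the functions
\[
J_t^\delta=\prod_j\det\tfrac12\bigl(\bar G_{t,j}^\delta+H_j^\delta\bigr)
\]
then satisfy $\limsup_\delta\limsup_t\int_K\min(M_0,J_t^\delta)\,dy\le V$ for every $M_0$. We have
\[
\log\frac{J_t^\delta}{V\rho}\le\frac{\min(M_0,J_t^\delta)}{V\rho}-1+\log^+\frac{J_t^\delta}{M_0}.
\]
The last term has integral $O(M_0^{-1/n})$, because $(J_t^\delta)^{1/n}$ is bounded in $L^1$ by Lemma~\ref{lem:trace}. Hence
\[
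\limsup_\delta\limsup_t\int_K\log\frac{J_t^\delta}{V\rho}\,d\mu\le1-\mu(K).
\]

By concavity, $\log\det\frac12(\bar G_{t,j}^\delta+H_j^\delta)$ is at least the mollified torus average of $\log\det\frac12(G_{t,j}+H_j)$. The latter functions are uniformly integrable near $K$. Indeed, they are bounded below by $\log\det\frac12H_j$, and above by $C\log(1+\operatorname{tr}G_t+\operatorname{tr}H)$. So mollification changes their integrals over $K$ by $o(1)$ as $\delta\to0$, uniformly in $t$. We obtain
\begin{equation}\label{eq:mixed}
\limsup_t\int_{K\times\T}\Bigl(\sum_j\log\det\tfrac12(G_{t,j}+H_j)-\log(V\rho)\Bigr)d\mu\le1-\mu(K).
\end{equation}
Every subsequence has a further subsequence satisfying \eqref{eq:mixed}. So it holds for the whole sequence.

Now put
\[
\Delta_t=\sum_j\log\frac{\det\frac12(G_{t,j}+H_j)}{\sqrt{\det G_{t,j}\det H_j}}+\frac12\log\frac{\prod_j\det G_{t,j}}{\det G_t}.
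\]
The $j$-th summand is nonnegative, and it is small only if the eigenvalues of $H_j^{-1}G_{t,j}$ are close to one. The last term is nonnegative by Fischer's inequality, and it is small only if $G_t$ is relatively close to its block diagonal part. By \eqref{eq:mixed} and Lemma~\ref{lem:volume},
\[
\limsup_t\int_{K\times\T}\Delta_t\,d\mu\le1-\mu(K)-\frac12\int_K\log\frac{\det H}{V\rho}\,d\mu .
\]
The left side increases with $K$. The right side tends to $-\frac12\mathscr E(P)\le0$ as $K$ exhausts $\Sigma$. So $\Delta_t\to0$ in $L^1_{\rm loc}$, and $G_t\to H$ in measure.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:formula} and~\ref{thm:all}]
Consider a regular sequence. The maps $P^k$ are uniformly bounded by Lemma~\ref{lem:dominant}. Any weak limit point $P$ is attainable, and $\mathscr E(P)\ge0$ by Proposition~\ref{prop:entropy}. Theorem~\ref{thm:compare} shows that $G_t\to H(P)$ in measure and that $\det H(P)=V\rho$. The structure of $H(P)$ was described in Section~\ref{sec:prel}. This proves Theorem~\ref{thm:all}.

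If $x$ is non-resonant, then by Lemmas~\ref{lem:nonres} and~\ref{lem:dominant} every sequence $t\to x$ is regular and gives the same maps $P^k$. One and the same $P$ therefore serves for all sequences. Theorems~\ref{thm:main} and~\ref{thm:formula} follow, with $H^x=H(P)$.
\end{proof}

\section{Intersections of quadrics}\label{sec:ex}

We first check that the family \eqref{eq:quadrics} satisfies our assumptions. For general quadrics, the divisors of the $a_j$, $b_j$ and $Q_j$ have simple normal crossings on $\{Q_0=0\}$. The total space is thus locally a product of smooth factors and of singularities $ab=tQ$. Blowing up the ideals $(a_j,t_j)$ gives a small resolution, which is semistable and does not change the smooth fibers.

The Poincar\'e residue $\Omega$ vanishes nowhere on this model, and the corners are the two points $a=b=Q_0=0$. The residues of $\Omega$ at these points are opposite, by the residue theorem on the line $a=b=0$. Hence $\rho=1/2$. Since $V=2^{n+1}/n!$, the number $V\rho=2^n/n!$ is the volume of the cross-polytope $\Diamond=\{p\mid\sum|p_j|\le1\}$.

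\begin{proof}[Proof of Theorem~\ref{thm:quadrics}]
Let $T_\ell$ be the optimal map between the uniform probability measures on $(-1,0)^n$ and on $\Diamond$, for the cost $\sum\ell_j(y_j-p_j)^2$. By Brenier's theorem, $T_\ell(y)=\nabla v(\ell y)$ for a convex function of the form $v(\xi)=\sup_{p\in\Diamond}(p\cdot\xi-v^*(p))$.

Write $p_j^\pm$ for the positive and negative parts of $p_j$. The upper semicontinuous regularization of
\[
\sup_{p\in\Diamond}\Bigl(\sum_jp_j^+\log|a_j|+\sum_jp_j^-\log|b_j/t_j|+\Bigl(1-\sum_j|p_j|\Bigr)\log|c|-v^*(p)\Bigr)
\]
is a psh metric on $L|_{X_t}$. Since $b_j/t_j=Q_j/a_j$, its weight in the frame $c$ equals $v(\xi)+O(1)$ near both corners.

Two convex functions of one variable at bounded distance, one of them $1$-Lipschitz, have derivatives that differ by $O(\sqrt\ell)$ in $L^1$ on an interior interval of length $O(\ell)$. To see this, compare difference quotients at step $\sqrt\ell$. Applying this in each variable, we find that the slope map of our metric differs from $T_\ell$ by $o(1)$ in $L^1_{\rm loc}$.

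By \cite[Theorem 2.1]{CGS}, for absolutely continuous marginals and $\ell_{j+1}/\ell_j\to0$, the maps $T_\ell$ converge in $L^2$ to the Knothe map $P$. This is the triangular map that matches the successive conditional distributions monotonically. So $P$ is attainable.

On $\Diamond$, the conditional density of $p_j$ given $p_{<j}$ is proportional to $(R_{j-1}-|p_j|)^{n-j}$, where $R_{j-1}=1-\sum_{i<j}|p_i|$. Therefore
\[
P_j=\operatorname{sign}(2y_j+1)\,R_{j-1}\bigl(1-\tau_j^{1/(n-j+1)}\bigr),\qquad R_j=\prod_{i\le j}\tau_i^{1/(n-i+1)} .
\]
The derivatives $\partial P_j/\partial y_j$ are the functions $H_j$ of the statement, and their product is $2^n/n!=V\rho$. Thus $\mathscr E(P)=0$, and Theorem~\ref{thm:compare} applies.
\end{proof}

\end{document}
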